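\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\fB}{\mathfrak B}\newcommand{\fC}{\mathfrak C}\newcommand{\fP}{\mathfrak P}\newcommand{\fW}{\mathfrak W}\newcommand{\fX}{\mathfrak X}\newcommand{\fY}{\mathfrak Y}\newcommand{\fZ}{\mathfrak Z}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ch}{ch}

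\newtheorem*{theo}{Theorem}
\newtheorem{pr}{Proposition}[section]
\newtheorem{thm}[pr]{Theorem}
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[pr]{Definition}
\newtheorem*{que}{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Uniruledness of rigid-analytic varieties with projective reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth proper $p$-adic rigid-analytic variety with projective reduction is uniruled if and only if its canonical class is not pseudo-effective, and that its cotangent bundle is generically semipositive when it is not uniruled. We also prove the transcendental Morse inequality and the duality between pseudo-effective and mobile classes for varieties with projective reduction.
\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler metric on a compact complex manifold has consequences of two kinds. It constrains the cohomology, for instance through Hodge symmetry. It also provides a class that can stand in for an ample line bundle in birational geometry. A central result of the second kind is that a compact K\"ahler manifold is covered by rational curves exactly when its canonical class is not pseudo-effective. For projective manifolds this combines the theorems of Miyaoka--Mori \cite{MM} and Boucksom--Demailly--P\u{a}un--Peternell \cite{BDPP}. The K\"ahler case was proved by Ou \cite{Ou}.

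In $p$-adic geometry, Shizhang Li \cite{SLi} proposed that the role of the K\"ahler condition be played by \emph{projective reduction}, that is, the existence of a formal model with projective special fiber. Hansen and Li \cite{HL} deduced Hodge symmetry in degree one from it, but Petrov \cite{Pet} showed that the symmetry can fail in every degree $\geq 3$. So the analogy breaks down for consequences of the first kind, and one wants to know whether it survives for those of the second.

\begin{que}
Does the canonical class detect uniruledness of a smooth proper rigid-analytic variety $X$ with projective reduction?
\end{que}

Here an ample line bundle on the special fiber need not lift, and $X$ may have no curves or divisors at all. Finding rational curves on the special fiber is not enough either, as the lifts of unirational K3 surfaces show. Our main result is a positive answer, with no assumption on the dimension, on $p$, or on the singularities of the model.

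\begin{theo}[Corollary \ref{maincor}]
Let $X$ be a smooth proper geometrically connected rigid-analytic variety of dimension $n\geq1$ with projective reduction over a discretely valued $p$-adic field.

(i) $X$ is uniruled if and only if $K_X$ is not pseudo-effective.

(ii) If $X$ is not uniruled, then $(\det Q\cdot A_1\cdots A_{n-1})\geq 0$ for every torsion-free quotient $Q$ of $\Omega^1_X$ and all nef line bundles $A_i$ on the projective special fiber of a model of $X$.
\end{theo}

Pseudo-effective classes are the limits of big ones, and a class is big if on some modification it is the sum of an effective divisor and a nef class of positive volume on the special fiber (Definition \ref{defvol}). For line bundles on a projective variety this is the usual notion. Part (ii) is the analogue of Miyaoka's theorem \cite{Miy}. For a smooth model with projective special fiber $X_0$, the theorem implies that $X$ is uniruled as soon as $K_{X_0}$ is not pseudo-effective (Corollary \ref{good}).

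The proof rests on the following observation. A line bundle on $X_0$ need not extend to the thickenings $\fX/p^N$, but \emph{a $t$-structure on $D^b(X_0)$ always does}. The stability conditions of Chunyi Li \cite{CLi}, which are available in any characteristic by \cite{LLL}, give a $t$-structure whose zeroth cohomology functor behaves like the global sections of a high power of an ample bundle. We thus obtain ``virtual sections'' on all $\fX/p^N$, of a degree that does not depend on $N$. They can be counted, and the ideals they generate converge to coherent ideals on $X$.

To produce rational curves we start from curves that exist only modulo $p^N$. Along them we construct families of jets with positive normal bundle. This step adapts the characteristic zero proof of the Miyaoka--Mori theorem by Dong, Gao, Guo, Sun, Wu and Xie \cite{jets}. A count of virtual sections then shows that some of these jets satisfy many equations of small degree. In the limit $N\to\infty$ the equations cut out the graph of a rational curve. The methods used for complex K\"ahler manifolds, namely foliations and holomorphic $2$-forms in \cite{Ou} and disc functionals in \cite{LSWZ}, play no role.

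Virtual sections also give the numerical description of pseudo-effectivity that we need. For compact K\"ahler manifolds the next statement was conjectured in \cite{BDPP}, and Witt Nystr\"om \cite{WN} proved it for transcendental classes on projective manifolds.

\begin{pr}[Proposition \ref{morse}]
Nef classes $A,B$ on a proper $n$-dimensional rigid-analytic variety with projective reduction satisfy $\vol(A-B)\geq (A^n)-n(A^{n-1}\cdot B)$. A class is pseudo-effective if and only if it is non-negative on all mobile classes.
\end{pr}

{\bf Notation.} Let $K$ be a complete discretely valued field of characteristic zero with uniformizer $\pi$ and perfect residue field $k$ of characteristic $p$. Extensions of $K$ are fields of the same kind unless we say otherwise. Our statements are insensitive to such extensions, so we take $k$ algebraically closed. A \emph{variety} is a proper geometrically integral rigid-analytic space. A \emph{projective model} $\fY$ of a variety $Y$ is a flat formal model whose special fiber $Y_0$ is projective. The obstructions to lifting a line bundle from $Y_0$ to $\fY/\pi^N$ lie in $k$-vector spaces, so some power of it always lifts. In particular $\fY/\pi^N$ is projective.

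A \emph{class} on $\fY$ is an element of $\Pic(Y_0)\otimes\bQ$. A line bundle on $Y$ extends to an admissible blow-up of $\fY$ and gives a class there. For a closed subspace $Z\subset Y$ of pure dimension $d$, the number $(A_1\cdots A_d\cdot Z)$ is computed on the special fiber of the flat closure of $Z$. We omit $Z$ if $Z=Y$. We use the following consequences of the specialization map on Grothendieck groups of coherent sheaves, valid over any complete non-archimedean field (cf.\ \cite{SLi}). These numbers depend only on the cycle of $Z$ and satisfy the projection formula. If $A_1$ comes from a line bundle on $\fY$, they depend only on its generic fiber, and they equal $(A_2\cdots A_d\cdot D)$ when this bundle restricts to $\cO_Z(D)$.

A \emph{rational curve} is a non-constant map $\bP^1_F\to X_F$ with $F\supset K$ complete and algebraically closed. We call $X$ \emph{uniruled} if rational curves cover a dense Zariski open subset.

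\section{Virtual sections}

In this section we construct the substitute for an ample line bundle. Let $\fX$ be a projective model and let $\iota:X_0\to\bP^R_k$ be an embedding, with $L=\iota^*\cO(1)$ and hyperplane class $H$. Fix $r_0$ such that $\cO_{X_0}$ and the ideal sheaves of all subschemes of $X_0$ of length $\leq 2$ are $r_0$-regular. Let $\cT\subset D^b_{\mathrm{coh}}(\fX)$ be the full subcategory of complexes whose cohomology is killed by a power of $\pi$.

For a line bundle $\theta$ on $X_0$, call a coherent sheaf $\cG$ on $\fX$, or on a base change of $\fX$, \emph{$\theta$-generated} if $(\cG/\pi\cG)\otimes\theta$ is globally generated. Quotients and sums of $\theta$-generated sheaves are $\theta$-generated. The product of a $\theta$-generated ideal and a $\theta'$-generated ideal is $\theta\otimes\theta'$-generated.

\begin{pr}\label{virtual}
There are $z\in\mathbb C$ and an integer $m\geq2$ with the following property. For every line bundle $M$ on $X_0$ there are a bounded $t$-structure on $\cT$ with heart $\cA$ and an additive function $\ell:\cA\to\bR_{\geq0}$ such that:

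(i) torsion coherent sheaves lie in $\cT^{\geq0}$;

(ii) if $G$ is a sheaf on $X_0$ and $G\otimes M$ is $r_0$-regular, then $G\in\cA$ and $\ell(G)=\operatorname{Re}\int_{\bP^R}e^{zH}\ch(\iota_*(G\otimes M))$; in particular $\ell(k(x))=1$ for closed points $x$;

(iii) for $E\in\cA$ the sheaves $\cH^j(E)$ vanish for $j>0$, and $\cH^0(E)$ is $M\otimes L^m$-generated.
\end{pr}

For a torsion sheaf $\cG$ we write $\Gamma(\cG)=H^0_\cA(\cG)$ and $\ell^j(\cG)=\ell(H^j_\cA(\cG))$. By (i), $\Gamma$ is left exact, and every map from an object of $\cA$ to $\cG$ factors uniquely through $\Gamma(\cG)\to\cG$. By (iii), such a map $E\to\cG$ factors through $\cH^0(E)$. Its image is an $M\otimes L^m$-generated subsheaf of $\cG$, which we call the \emph{sheaf image}.

We take the following theorem as an input. It is due to Chunyi Li \cite{CLi} for smooth complex varieties, and was extended to projective schemes over any field in \cite{LLL}.

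\begin{thm}\label{li}
For all sufficiently large rational $a$ there is a Bridgeland stability condition on $D^b(\bP^R_k)$ with central charge $Z(E)=-\int e^{-\sqrt{-1}\,aH}\ch(E)$ whose slicing $\cP$ has the following properties. Skyscraper sheaves of points are stable of phase $1$. The bundles $\cO(j)$ are semistable, and their phases $\phi_j$ increase from $1-R$ to $1$ as $j$ goes from $-\infty$ to $\infty$. The categories $\{E:\iota_*E\in\cP(\phi)\}$ form a slicing of $D^b(X_0)$.
\end{thm}

These stability conditions are descended from a power of an elliptic curve, on which all line bundles are stable. The phases $\phi_j$ follow the argument of $Z(\cO(j))=-(j-\sqrt{-1}\,a)^R/R!$. The last property comes from Polishchuk's criterion \cite{Pol}, which does not require $X_0$ to be smooth.

\begin{proof}[Proof of Proposition \ref{virtual}]
Choose $b\in\bZ$ with $\phi_{b-r_0-R-1}>\frac12$. For $E\in D^b(X_0)$ put $E^\flat=\iota_*(E\otimes M\otimes L^b)$. Then $\cA_0=\{E:E^\flat\in\cP(\frac12,\frac32]\}$ is the heart of a bounded $t$-structure, and $\ell(E)=-\operatorname{Re}Z(E^\flat)$ is non-negative on it. We first check (i)--(iii) on $X_0$.

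If the top cohomology sheaf of a semistable object of phase $>1$ is in degree $q$, the object maps non-trivially to some $k(x)[-q]$, so $q<0$. Such an object has no maps to sheaves. Hence sheaves lie in $\cP(\leq1)$, which gives (i). An $r_0$-regular sheaf has a finite left resolution by sums of $\cO(-j)$ with $j\leq r_0+R+1$. Its twist by $\cO(b)$ therefore lies in $\cP(\frac12,1]$, which gives (ii).

For $E\in\cA_0$, Serre duality gives
$$\bH^q(E\otimes M\otimes L^j)^\vee=\Hom\big(E^\flat,\cO(b-j-R-1)[R-q]\big).$$
Comparing phases, we find $j_0$, independent of $E$ and $M$, such that
\begin{equation}\label{vanishing}
\bH^q(E\otimes M\otimes L^j)=0\quad\text{for all }q>0,\ j\geq j_0.
\end{equation}
Any $E\in D^b(X_0)$ satisfying (\ref{vanishing}) has $\cH^{>0}(E)=0$. The Koszul complex shows that the graded module $\bigoplus_{j\geq m}\bH^0(E\otimes M\otimes L^j)$ is generated in degree $m=\max(j_0+R,2)$. So $\cH^0(E)\otimes M\otimes L^m$ is globally generated.

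Now let $i:X_0\to\fX$ be the inclusion. The Koszul complex of $\pi$ gives a triangle $E[1]\to Li^*i_*E\to E$. Hence for $E,E'\in\cA_0$ the group $\Hom(i_*E,i_*E'[q])$ is zero for $q<0$ and equals $\Hom(E,E')$ for $q=0$. Thus $i_*\cA_0$ is an admissible abelian subcategory of $\cT$, and it generates $\cT$. By \cite[1.3.13, 1.3.14]{BBD} its closure $\cA$ under extensions is the heart of a bounded $t$-structure (a similar extension is used in \cite{IUU}). The function $\ell$ extends because $K_0(\cT)=K_0(D^b(X_0))$. Property (i) passes to extensions. For $E\in\cA$ the complex $Li^*E$ is an iterated extension of objects of $\cA_0$ and $\cA_0[1]$. It therefore satisfies (\ref{vanishing}), and (iii) follows.
\end{proof}

We will pass from thickenings to the generic fiber by an ultralimit. Let $K_N$, $N\geq1$, be finite extensions of $K$ with rings of integers $\cO_N$, and put $\Pi=\prod_N\cO_N$. Fix a non-principal ultrafilter $\cU$. The completion of $\Pi[1/\pi]$ for the seminorm $\lim_\cU|a_N|$ is a complete non-archimedean field $K_\infty$, with ring of integers $\cO_\infty$. Its valuation need not be discrete.

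The ring $\Pi$ is semihereditary, so finitely presented $\Pi$-algebras are coherent \cite[\S7.3]{Gl}. Hence the sections of a finitely presented sheaf on a finitely presented projective $\Pi/\pi^s$-scheme form a finitely presented module \cite[I.8]{FK}, and such a module is the product of its components. In particular, the sheaf vanishes if all its components do. So an inclusion of finitely generated ideals over $\Pi/\pi^s$ that holds for $\cU$-almost all $N$ holds over $\cO_\infty/\pi^s$. If all $K_N$ equal $K$, then $K_\infty$ is discretely valued, $\cO_\infty/\pi^s$ is the ultrapower of $\cO_K/\pi^s$, and the converse holds too.

\begin{lm}\label{limit}
Let $J_N$ be ideals on $\fX_{\cO_N}$ containing $\pi^N$ such that $J_N/(\pi^N)$ is $\theta$-generated. There is a $\theta$-generated coherent ideal $J$ on $\fX_{\cO_\infty}$ with the following property. For each $s$, some finitely generated ideal $J^{(s)}$ on $\fX\otimes\Pi/\pi^s$ induces the reductions modulo $\pi^s$ of $J$ and of all $J_N$ with $N\geq s$.
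\end{lm}

\begin{proof}
We regard $J^{(s)}$ as an ideal containing $\pi^s$, start from $J^{(0)}=\cO$, and ignore finitely many factors of $\Pi$ at each step. Given $J^{(s)}$, the module $H^0((J^{(s)}/\pi J^{(s)})\otimes\theta)=\prod H_N$ is finitely presented, so the $H_N$ have a bounded number of generators. For $N>s$ the sheaf $(J_N+(\pi^{s+1}))/(\pi J_N+(\pi^{s+1}))$ is a quotient of $J_N/(\pi^N)$. Its twist by $\theta$ is therefore generated by a submodule of $H_N$. Since $\cO_N$ is a discrete valuation ring, these submodules also have a bounded number of generators. Their product defines $J^{(s+1)}$, and $J^{(s+1)}+(\pi^s)=J^{(s)}$ because this holds in every component.

Base change to $\cO_\infty$ and put $J=\bigcap J^{(s)}$. On an affine open $\Spf S$, completeness gives $J+\pi^sS=J^{(s)}$. The saturation $J'=J[1/\pi]\cap S$ is finitely generated \cite[\S1]{BL}, so $\pi^cJ'\subset J$ for some $c$. For $s\geq c$ this gives $J\cap\pi^{s+1}S\subset\pi J$, whence
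$$J/\pi J=J^{(s+1)}/\pi J^{(s)}.$$
As $\pi^cJ'$ and $J/\pi J$ are finitely generated, so is $J$. Finitely generated ideals are $\pi$-adically closed, so $J$ is compatible with shrinking $\Spf S$. The displayed equality shows that $J$ is $\theta$-generated.
\end{proof}

\section{Morse inequality and duality}

Throughout this section $\fY$ is a projective model of a variety of dimension $n\geq1$.

\begin{df}\label{defvol}
A \emph{modification} of $\fY$ is a morphism of projective models $\mu:\fY'\to\fY_{\cO_{K'}}$, for some extension $K'$, that is an isomorphism over a dense Zariski open subset of $Y_{K'}$. For a class $\theta$ on $\fY$ and a nef class $A$ on a modification, write $A\leq\theta$ if $\mu^*\theta-A$ is the class of an effective $\bQ$-Cartier divisor on $\fY'$. Put $\vol(\theta)=\sup_{A\leq\theta}(A^n)$, and $\vol(\theta)=0$ if there is no such $A$. We call $\theta$ \emph{big} if $\vol(\theta)>0$, and \emph{pseudo-effective} if $\theta+L$ is big for every ample class $L$.

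A \emph{mobile class} consists of a morphism of projective models $g:\fZ\to\fY_{\cO_{K'}}$ that is surjective on generic fibers, together with nef classes $A_1,\dots,A_{\dim Z-1}$ on $\fZ$. The value of $\theta$ on it is $(g^*\theta\cdot A_1\cdots A_{\dim Z-1})$.
\end{df}

\begin{pr}\label{morse}
(i) For nef classes $A,B$ on $\fY$ we have $\vol(A-B)\geq(A^n)-n(A^{n-1}\cdot B)$.

(ii) A class is pseudo-effective if and only if it is non-negative on all mobile classes.
\end{pr}

By (ii), pseudo-effectivity of a line bundle on $Y$ does not depend on the model. For smooth projective $Y$ it is the usual notion: one direction follows from the definition, and the other from (ii) and \cite{BDPP}. The proof of (i) counts leading exponents, as in the theory of Okounkov bodies \cite{LM,DRWXZ}. The deduction of (ii) is the orthogonality argument of \cite{BDPP}.

\begin{proof}[Proof of (i)]
First let $A$ and $B$ be very ample line bundles. We will find $m''$ such that
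\begin{equation}\label{morseq}
\vol\big(q(A-B)+m''A\big)\geq q^n\big((A^n)-n(A^{n-1}\cdot B)\big)-O(q^{n-1}).
\end{equation}
The general case follows by applying this to multiples of $A+\varepsilon L$ and $B+2\varepsilon L$ with $L$ ample, and letting $q\to\infty$ and then $\varepsilon\to0$.

\emph{Step 1.} Apply Proposition \ref{virtual} to the embedding given by $A$ and to $M=(A\otimes B^{-1})^q$. For a general $D\in|B|$, the cokernel $Q$ of $\cO_{Y_0}\to\cO(qD)=B^q$ is filtered by $q$ sheaves, each of which embeds in $B^q|_D$. For large $q$ both $B^q$ and $B^q|_D$ lie in $\cA$, so
$$(\ell^0-\ell^1)(\cO_{Y_0})=\ell(B^q)-\ell^0(Q)\geq\ell(B^q)-q\,\ell(B^q|_D)=:h_q.$$
By Proposition \ref{virtual}(ii), $n!\,h_q$ has the form of the right-hand side of (\ref{morseq}). We may assume $h_q>0$. The function $\ell^0-\ell^1$ is superadditive on short exact sequences of sheaves, so $\ell^0(\cO/\pi^N)\geq Nh_q$.

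For a coherent ideal $I$, the difference $\ell^0(I/\pi^NI)-\ell^0(I/\pi^{N-s}I)$ is the value of $\ell$ on the image of $\Gamma(I/\pi^NI)\to\Gamma(I/\pi^sI)$. For $s=1$ these numbers decrease with $N$ to a limit $c(I)$. Hence for any $s$ that image has $\ell\geq s\,c(I)$, and $\ell^0(I/\pi^sI)=s\,c(I)+o(s)$. We have shown that $c(\cO)\geq h_q$.

\emph{Step 2.} After a finite extension, made before Step 1, there is a smooth point $y\in Y(K)$. Choose local coordinates at $y$ and list the exponents $w_1<w_2<\cdots$ of monomials in graded lexicographic order. Let $I_j\subset\cO_\fY$ be the ideal of functions whose expansion at $y$ involves only exponents $\geq w_j$. Then $I_1=\cO$, each $\cO/I_j$ is flat over $\cO_K$, and $I_j/I_{j+1}\simeq\cO_K$. So $0\leq c(I_j)-c(I_{j+1})\leq1$. Say that an ideal has \emph{exponent} $w_j$ if it is contained in $I_j$ but not in $I_{j+1}$. Exponents add under products.

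We claim that $c(I_j)=0$ for large $j$. Otherwise the sheaf image of $\Gamma(I_N/\pi^NI_N)$ in $\cO/\pi^N$ is non-zero modulo $\pi$ for every $N$. Lemma \ref{limit}, with all $K_N=K$, then gives a non-zero ideal that vanishes to infinite order at $y$. This is impossible on a variety.

Suppose that $c(I_j)>c(I_{j+1})$, and fix $s$ with $\ell^0(I_{j+1}/\pi^sI_{j+1})<s\,c(I_j)$. For all $N\geq s$ the map from $\Gamma(I_j/\pi^NI_j)$ to $(I_j/I_{j+1})/\pi^s$ is then non-zero. So Lemma \ref{limit}, applied to the sheaf images, gives an $M\otimes A^m$-generated ideal of exponent $w_j$ over $K_\infty$. By the claim, the set $S$ of exponents obtained in this way has at least $h_q$ elements.

The ideals $I_j$ with $w_j\in\{0,1\}^n$ are $A^{m'}$-generated for some $m'$ independent of $q$. Put $m''=m+m'$ and $\theta=M\otimes A^{m''}$. Taking products, we get a $\theta$-generated ideal $J_w$ of exponent $w$ for every $w\in S+\{0,1\}^n$. The convex hull $\Delta$ of these $w$ has volume at least $h_q$.

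\emph{Step 3.} Map the torus $\Spf\cO_\infty\langle u_1^{\pm1},\dots,u_n^{\pm1}\rangle$ into the residue class of $y$ by setting the local coordinates equal to $\pi^{\omega_1}u_1,\dots,\pi^{\omega_n}u_n$. Take for $\omega$ a large multiple of a positive weight vector under which each of our finitely many $w$ is lighter than all larger exponents. Then $J_w$ pulls back to an ideal $(\pi^{a_w})$, and every local section of $J_w$, divided by $\pi^{a_w}$, reduces to a scalar multiple of $u^w$. After multiplying the $J_w$ by powers of $\pi$ we may assume that all $a_w$ are equal.

Let $\mu:\fY'\to\fY_{\cO_\infty}$ be the blow-up of $J=\sum J_w$. The line bundle $A'=\mu^*\theta\otimes J\cO_{\fY'}$ on $Y'_0$ is generated by the sections of the sheaves $(J_w/\pi J_w)\otimes\theta$, and $A'\leq\theta$. The torus lifts to $\fY'$. On its special fiber, the morphism defined by these sections is given by the monomials $u^w$. So the image of $Y_0'$ contains a toric variety of dimension $n$ and degree $n!\vol(\Delta)$. Thus $(A'^n)\geq n!\,h_q$, which proves (\ref{morseq}).
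\end{proof}

\begin{proof}[Proof of (ii)]
A class $\theta$ with $A\leq\theta$ is non-negative on mobile classes, as one sees on the main component of $Z\times_YY'$. Hence so is any pseudo-effective class.

Conversely, suppose that $M$ is not pseudo-effective. Fix an ample $L$ such that $t_0=\inf\{t:M+tL\text{ is big}\}$ is positive. Choose rational numbers $0<t'<t_0<t$ with $2n(t-t')<t$, and write $\theta=M+tL=L_1-L_2$ with $L_1,L_2$ ample. If $A\leq\theta$, all mixed intersection numbers of $A,L_1,L_2$ are bounded by those with $A$ replaced by $L_1$. In particular $0<\vol(\theta)<\infty$. For rational $0<s<1$, part (i) gives
$$\vol(\theta)\geq\vol\big((1-s)A+sL_1-sL_2\big)\geq(A^n)+ns\big((\theta-A)\cdot A^{n-1}\big)-Cs^2,$$
with $C$ independent of $A$ and $s$. Take $s$ small and $A$ with $(A^n)\geq\vol(\theta)-s^2$. Then $(A^n)>0$ and $(\theta\cdot A^{n-1})\leq2(A^n)$.

The class $A-(t-t')L$ is not big, because $M+t'L$ is not. So (i) gives $0<(A^n)\leq n(t-t')(L\cdot A^{n-1})$. Therefore
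$$(M\cdot A^{n-1})\leq\big(2n(t-t')-t\big)(L\cdot A^{n-1})<0.\qedhere$$
\end{proof}

\section{Jets along approximate curves}\label{sjets}

In this section and the next, $X$ is a smooth variety of dimension $n$ with a projective model $\fX$, and $L$ is very ample on $X_0$. Let $V\subset T_X$ be a saturated subsheaf of rank $r\geq1$ with annihilator $\cN\subset\Omega^1_X$, and let $X^\circ$ be the open subset on which $V$ is a subbundle. We choose $\fX$ so that $\det V$ extends to it. Let $g:\fY\to\fX$ be a morphism of projective models with $\dim Y=d\geq1$, and let $A_1,\dots,A_{d-1}$ be nef classes on $\fY$. We assume that
\begin{equation}\label{hyp}
g^{-1}(X\setminus X^\circ)\text{ has codimension}\geq2\text{ in }Y,\qquad(g^*\det V\cdot A_1\cdots A_{d-1})>0.
\end{equation}
The main case is $V=T_X$, where the first condition is automatic.

By perturbation and scaling we make the $A_i$ ample line bundles. By the reduced fiber theorem \cite{BLR} we may assume, after a finite extension, that $Y_0$ is reduced. Fix a rational $\varepsilon>0$ with $(g^*(\det V-\varepsilon L)\cdot A_1\cdots A_{d-1})>0$. For $\nu\geq1$ put
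$$\eta=\frac{\varepsilon}{2r\nu}\Big(1+\frac12+\dots+\frac1\nu\Big).$$
What matters later is that $\nu\eta\to\infty$.

A \emph{jet} over a valued field $F$ is a map $\gamma:\operatorname{Sp}F[t]/t^{\nu+1}\to X^\circ$ such that $\gamma^*\cN\to(F[t]/t^\nu)\,dt$ is zero. It is \emph{integral} if it extends to a map $\Spf\cO_F[t]/t^{\nu+1}\to\fX$. Jets form a bundle $J_\nu V$ over $X^\circ$. Its algebra of functions is graded by the rescaling of $t$. This algebra is locally polynomial, with indecomposables $V^\vee$ in each degree $1,\dots,\nu$; integrability of $V$ is not needed for this \cite{Dem}.

The following proposition is the output of this section.

\begin{pr}\label{ribbon}
Let $\nu,N\geq1$ and let $U\subset Y_0$ be a dense open subset. There exist a finite extension $K'$ with ring of integers $\cO'$, a projective semistable curve $\fC$ over $\cO'$, a line bundle $\lambda$ on $\fC$, a morphism
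$$\Phi:\fZ/\pi^N\to\fX,\qquad\fZ=\Spec_\fC(\cO\oplus\lambda\oplus\dots\oplus\lambda^\nu),$$
and a set of components of $C_0$, called active, with the following properties. For a component $v$ write $\delta_v=-\deg\lambda|_v$ and $l_v=\deg\Phi^*L|_v$.

(a) $\delta_v\geq\eta\,l_v$ for all $v$, and $\sum_{v\ \mathrm{active}}\delta_v>\frac12\sum_v\delta_v$.

(b) Let $b\in\fC(\cO')$ reduce to a general point of an active component. Then the restriction of $\Phi$ to the fiber over $b$ is the reduction of an integral jet $\gamma$. Its base point is $g(y)$ for some $y\in\fY(\cO')$ that reduces into $U$. The reduction of $\gamma$ to $k$ is non-constant modulo $t^{j+1}$ for some $j\leq2/\eta$.
\end{pr}

The numerical input is the following step of \cite{jets}, whose proof we recall.

\begin{lm}\label{harmonic}
Let $B$ be a smooth connected projective curve over $\overline K$. Let $\cE$ be a locally polynomial graded $\cO_B$-algebra whose indecomposables lie in degrees $1,\dots,\nu$ and form, in each of them, a bundle of rank $r$ and degree $-\Delta$. Let $\tau<\frac{\Delta}{r\nu}\sum_{j\leq\nu}\frac1j$ be rational. Then there are a finite cover $C\to B$, a line bundle $\lambda$ on $C$ with $\deg\lambda<-\tau[C:B]$, and a graded homomorphism $\cE_C\to\bigoplus_{j\geq0}\lambda^j$ that is non-zero in some positive degree.
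\end{lm}

\begin{proof}
On the weighted projective bundle $\Proj\cE$, with fiber class $f$, we have
$$(\cO(1)+\tau f)^{r\nu}=(\nu!)^{-r}\Big(r\nu\tau-\Delta\sum_{j\leq\nu}\tfrac1j\Big)<0.$$
By Kleiman's theorem this $\bQ$-divisor is negative on some curve. The curve dominates $B$, because $\cO(1)$ is relatively ample. A finite cover of it lifts to the weighted projective stack, and we let $\lambda$ be the pullback of $\cO(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ribbon}]
\emph{Step 1: coordinates.} Choose a smooth affine open $\fW\subset\fY$ with $W_0\subset U$ dense in $Y_0$. Shrink it so that $g(W)\subset X^\circ$, each connected component of $\fW$ maps into an affine open of $\fX$, the bundle $g^*V$ has a frame on $W$, and the model of $g^*\det V$ is trivial on $\fW$. Choose homogeneous coordinates $z$ on $g^*J_\nu V\simeq W\times\mathbb A^{r\nu}$ that induce the dual frame in each degree.

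A jet is integral exactly when the Taylor coefficients $\xi$ of finitely many topological generators of the chart of $\fX$ are integral. The $\xi$ are polynomials in $z$ over $\cO(W)$, and conversely. Hence there is a constant $c$, independent of $N$, with the following property:

\smallskip
\noindent$(*)$ If two points of $\fW$ are congruent modulo $\pi^{N+c}$, and two jets over them have the same coordinates $z$, then one jet is integral if and only if the other is. In that case they are congruent modulo $\pi^N$.
\smallskip

\emph{Step 2: a curve.} For $q$ large and divisible, the bundles $A_i^q$ and all their sections lift to $\fY/\pi^{N+c}$. General sections cut out a curve $B_0\subset Y_0$ such that $B_0\cap W_0$ is smooth and dense in $B_0$. This curve avoids the closure of $g^{-1}(X\setminus X^\circ)$ and the locus where $Y_0$ is not Cohen--Macaulay, since both have codimension $\geq2$. In particular the sections form a regular sequence along $B_0$. Lift them modulo $\pi^{N+c}$.

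Choose an affine open $\fW'\subset\fY$ containing the finite set $B_0\setminus W_0$. Lift the equations further, separately on $\fW$ and on $\fW'$. This gives flat formal curves $\fB_1\subset\fW$ and $\fB_2\subset\fW'$ that agree modulo $\pi^{N+c}$ on the overlap. There they are smooth and affine, so the identification lifts to an isomorphism. Gluing along it gives a flat formal curve $\fB$ with special fiber $B_0$, which is algebraizable. Its two charts map to $\fY$, and on the overlap the two maps are congruent modulo $\pi^{N+c}$. Lift $g^*L|_{B_0}$ to a line bundle $\cL$ on $\fB$.

Glue the two pullbacks of $J_\nu V$ by the identity in the coordinates $z$. We get a graded algebra $\cE$ on the generic fiber of $\fB$, with the same indecomposables $\cV^\vee$ in each degree. On each component of $\fW$ the determinant of the frame is a constant multiple of a generator of the model of $g^*\det V$. So $\det\cV$ has a model on $\fB$ whose reduction is $g^*\det V|_{B_0}$. Hence $\deg\cV>\varepsilon\deg\cL$, and the same holds on the normalization $B$ of some geometric component. Apply Lemma \ref{harmonic} with $\tau=2\eta\deg\cL|_B$. We obtain a cover $C$ of $B$ and a line bundle $\lambda$ with
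\begin{equation}\label{negative}
\deg\lambda<-2\eta\deg\cL|_C.
\end{equation}
Over each of the two charts we also obtain a family of jets, generically non-constant, whose Taylor coefficients of order $j$ are sections of $\lambda^j$.

\emph{Step 3: a model of $\lambda$.} After a finite extension, choose a regular semistable model $\fC_1\to\fB$ of $C$, and extend $\lambda$ to a line bundle $\lambda_0$ on it. For each component $v$ let $a_v\in\bQ$ be minimal such that, for all $j\geq 1$, the Taylor coefficients of order $j$ are regular at the generic point of $v$ as sections of $j(\lambda_0+a_vv)$. By $(*)$ this does not depend on the chart. Put $\lambda_1=\lambda_0+\sum a_vv$.

By (\ref{negative}), $-\lambda_1-\eta\cL$ has positive degree on the generic fiber. It therefore has a relative Zariski decomposition
$$-\lambda_1-\eta\cL=P+D.$$
Here $D$ is the smallest effective vertical $\bQ$-divisor for which $P$ has non-negative degree on every component. By minimality, $P$ has degree zero on the components of $D$. By (\ref{negative}), $\deg P>\eta\deg\cL$.

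Adjoin roots of local equations of a multiple of $\sum a_vv+D$, so that this divisor becomes Cartier. Let $\fC$ be a semistable model, dominating $\fC_1$, of a geometric component of the resulting cover. We now write $\lambda$ for the pullback of $\lambda_1+D$, which is a line bundle on $\fC$. The Taylor coefficients are regular sections of the powers of $\lambda$, because suitable powers of them are regular on $\fC_1$ and $\fC$ is normal. They define a morphism to $\fX$ from the part of $\fZ$ over each chart. By $(*)$ these morphisms glue modulo $\pi^N$, and this defines $\Phi$.

Call a component of $C_0$ active if the pullback of $P$ has positive degree on it. Since $-\lambda=\eta\cL+P$, property (a) holds. An active component $v$ dominates a component that is not in $D$, so some Taylor coefficient of positive order is non-zero on $v$. Let $j$ be the least such order. The coefficients of order $j$ define a non-zero map $\Phi^*\Omega^1_{X_0}|_v\to\lambda^j|_v$. Since $\Omega^1_{X_0}\otimes L^2$ is globally generated, $j\delta_v\leq2l_v$. As $\delta_v>0$, this gives $l_v>0$, and then $j\leq2/\eta$ by (a). Finally, $l_v>0$ shows that $v$ dominates a component of $B_0$, so its general point maps into $U$. This proves (b).
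\end{proof}

\section{Main theorem}

The degree of a map $\varphi:\bP^1_F\to X_F$ is the intersection number of its graph with $L$. We say that $\varphi$ is tangent to $V$ if $\varphi^*\cN\to\Omega^1_{\bP^1}$ vanishes.

\begin{thm}\label{main}
Under the assumptions (\ref{hyp}), there is a dense Zariski open subset of $Y$ whose image is covered by rational curves of bounded degree tangent to $V$.
\end{thm}

We use Proposition \ref{virtual} for $\fX$ with $M=\cO$. Set
$$\sigma=\lceil m/\eta\rceil,\qquad\kappa=200\sigma,\qquad\fP=\widehat{\bP}^1\times\fX,\qquad\theta=\cO(\kappa)\boxtimes L^m,\qquad\rho=2^n(\theta^{n+1}).$$
Thus $\rho=2^n(n+1)m^n(L^n)\kappa$. The numbers $\sigma,\kappa,\rho$ are $O(\nu/\log\nu)$, and we take $\nu$ so large that $\nu\geq\rho+\sigma$. The parameter $t$ of a jet will also be the coordinate on $\bP^1$, so that an integral jet has a graph in $\fP$. Fix $t_1,\dots,t_\kappa\in\cO_K$ with distinct residues.

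We need three lemmas. The first compares virtual sections with ordinary ones. Note that $W\mapsto\cO_\fX\otimes W$ is an exact functor from $\cO_K$-modules of finite length to $\cA$.

\begin{lm}\label{compare}
(i) Let $f:C_0\to X_0$ be a morphism from a reduced projective curve and let $G$ be a line bundle on $C_0$. Then $\ell^0(f_*G)\leq h^0(C_0,G\otimes f^*L^m)$.

(ii) Let $\cG$ be a torsion coherent sheaf on $\fX$ and $W\subset H^0(\fX,\cG)$ a submodule. Then the image $R(W)$ of $\cO_\fX\otimes W\to\Gamma(\cG)$ in $\cA$ satisfies $\ell(R(W))\geq\operatorname{length}W$.
\end{lm}

\begin{proof}
(i) If the right-hand side is zero, the sheaf image of $\Gamma(f_*G)$ is zero, and so $\Gamma(f_*G)=0$. Otherwise, replacing $G$ by $G(-x)$ for a suitable smooth point $x$ lowers the right-hand side by one and the left-hand side by at most one.

(ii) We may assume that $W\neq0$ and that $W$ generates $\cG$. Choose a surjection $\cG\to k(x)$ and let $W_1$ be the kernel of $W\to k(x)$. The induced map $R(W)\to k(x)$ kills $R(W_1)$. It is an epimorphism in $\cA$, because the ideal sheaf of $x$ in $X_0$ lies in $\cA$. We conclude by induction.
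\end{proof}

The next lemma produces equations. Its proof is in the spirit of the positivity lemma of Bayer and Macr\`i \cite{BM}.

\begin{lm}\label{equations}
For every $N$ and every dense open $U\subset Y_0$ there are a jet $\gamma$ as in Proposition \ref{ribbon}(b) and an ideal $J\ni\pi^N$ on $\fP_{\cO'}$ with the following properties. The sheaf $J/(\pi^N)$ is $\theta$-generated. The ideal $J$ vanishes on the graph of $\gamma$ modulo $\pi^N$. For some $i$, the special fiber of $V(J)\cap\{t=t_i\}$ has length at most one.
\end{lm}

\begin{proof}
Apply Proposition \ref{ribbon} with $3N$ in place of $N$. Let $\varpi$ be a uniformizer of $\cO'$, and put $e=[K':K]$ and $\delta=\sum\delta_v$. Choose $20\sigma\delta_v$ general points on each active component $v$ and lift them to sections. These form a divisor $S$ on $\fC$, of degree $s>10\sigma\delta$.

There is a line bundle on $C_0$ without cohomology: start from one with $H^1=0$ and subtract smooth points that lower $h^0$. Let $\Theta$ be a lift to $\fC$ of a general line bundle of that multidegree. Any line bundle $G$ on $C_0$ differs from one of multidegree zero by a divisor supported at smooth points. So, for any finite list of bundles $G$ given in advance,
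\begin{equation}\label{theta}
h^0(C_0,\Theta\otimes G)\leq\sum_v\max(0,\deg G|_v),
\end{equation}
with equality and $H^1=0$ if all $\deg G|_v\geq0$. Put $\Lambda=\Theta\otimes\lambda^{-\kappa}(S)$ and $\cG=\Phi_*(\cO_\fZ\otimes\Lambda/\pi^{3N})$.

On a component $v$, the bundle $\lambda^{j-\kappa}(S)\otimes\Phi^*L^m$ has degree $(\kappa-j)\delta_v+\epsilon_v$. Since $ml_v\leq\sigma\delta_v$, we have $0\leq\epsilon_v\leq21\sigma\delta_v$ and $\sum\epsilon_v\leq s+\sigma\delta\leq\frac{11}{10}s$. Filter by powers of $\varpi$ and by the degree in $\lambda$. Then Lemma \ref{compare}(i) and (\ref{theta}) give
\begin{equation}\label{upper}
\ell^0(\cG)\leq3eN\Big(\sum_{j=0}^{\kappa-1}(\kappa-j)\delta+(\kappa+21\sigma)\tfrac{11}{10}s\Big)\leq3eN\Big(\sum_{j=0}^{\kappa-1}(\kappa-j)\delta+\tfrac54\kappa s\Big).
\end{equation}

Let $W=\bigoplus_{j=0}^{\kappa-1}H^0(\fC/\pi^{3N},\lambda^j\otimes\Lambda)\subset H^0(\fX,\cG)$, and let $W'\subset W$ consist of the sections vanishing on $S$. By the equality case of (\ref{theta}), $W'$ has length $3eN\sum_j(\kappa-j)\delta$, and $W$ surjects onto the sections of $\bigoplus_{j<\kappa}\lambda^j\otimes\Lambda$ over $S/\pi^{3N}$.

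For $b\in S$ with jet $\gamma_b$, and $0\leq u\leq3eN$, let $R_{b,u}$ be the image in $\cA$ of the evaluation map
\begin{equation}\label{eval}
\cO_\fX\otimes(\cO'/\varpi^u)[t]_{<\kappa}\longrightarrow\gamma_{b*}\big(\cO'[t]/(\varpi^u,t^{\nu+1})\big).
\end{equation}
Restriction to $S$ maps $R(W)$ onto $\bigoplus_bR_{b,3eN}$ and kills $R(W')$. By (\ref{upper}) and Lemma \ref{compare}(ii), some $b\in S$ satisfies $\ell(R_{b,3eN})\leq\frac{15}4\kappa eN$. Fix this $b$, and write $\gamma=\gamma_b$ and $R_u=R_{b,u}$.

Multiplication by $\varpi$ identifies $R_{u-1}$ with $\varpi R_u$. Hence $\ell(R_{3eN})=\sum_{u=1}^{3eN}\ell(R_u/\varpi R_u)$. There are $2eN$ terms with $u>eN$, so one of them satisfies
\begin{equation}\label{layer}
\ell(R_u/\varpi R_u)<2\kappa.
\end{equation}
For this $u$ let $E\in\cA$ be the kernel of (\ref{eval}). Its sheaf image is an $L^m$-generated sheaf of polynomials in $t$, which we view as sections of $\cO(\kappa)$. Let $J$ be the ideal generated by these and by $\pi^N$. It has the first two properties.

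Suppose that for every $i$ the special fiber of $V(J)\cap\{t=t_i\}$ contains a subscheme $Z_i\subset X_0$ of length two. Reduce modulo $\varpi$, evaluate at the $t_i$, and restrict to the $Z_i$. This gives a map
$$\cO_\fX\otimes(\cO'/\varpi^u)[t]_{<\kappa}\to\cO_{X_0}^{\oplus\kappa}\to\bigoplus_i\cO_{Z_i}.$$
It is an epimorphism in $\cA$, by Lagrange interpolation and the choice of $r_0$. It kills $E$, so it factors through $R_u/\varpi R_u$. The target has $\ell=2\kappa$, which contradicts (\ref{layer}).
\end{proof}

The last lemma recognizes the zero locus. It follows the geometric Nullstellensatz of Ein and Lazarsfeld \cite{EL}.

\begin{lm}\label{bezout}
Let $F\supset K$ be complete and algebraically closed. Let $J$ be a $\theta$-generated coherent ideal on $\fP_{\cO_F}$ that vanishes on the graph of an integral jet $\gamma$. Suppose that some fiber of $V(J)_F\to\bP^1_F$ has length at most one. Then there is a map $\varphi:\bP^1_F\to X_F$ of degree at most $\rho$ that agrees with $\gamma$ modulo $t^{\nu+1-\rho}$.
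\end{lm}

\begin{proof}
By properness, $V(J)_F\to\bP^1_F$ is a closed immersion outside finitely many points of $\bP^1_F$. Thus, away from finitely many fibers, $V(J)_F$ is either empty or the reduced graph $G$ of a map $\varphi:\bP^1_F\to X_F$.

Blow up $J$, and let $E=\sum r_iE_i$ be the exceptional divisor on the generic fiber. On the special fiber of the blow-up, $\beta=\theta\otimes J\cO$ is globally generated and $\theta+\beta$ is ample. Since $\theta-\beta$ extends $\cO(E)$, we have $(\theta^j\cdot\beta^{n+1-j})\leq(\theta^{n+1})$ for all $j$. Hence
\begin{equation}\label{degree}
\sum_ir_i\big((\theta+\beta)^n\cdot E_i\big)=\big((\theta+\beta)^n\cdot(\theta-\beta)\big)\leq2^n(\theta^{n+1})=\rho.
\end{equation}
Each intersection number on the left is a positive integer, so all $r_i\leq\rho$.

If $G$ is present, exactly one component dominates $\bP^1$, say $E_1$. It has $r_1=1$ and is generically a $\bP^{n-1}$-bundle over $G$. The projection formula and (\ref{degree}) give $(\theta\cdot G)=(\theta\cdot\beta^{n-1}\cdot E_1)\leq\rho$, which bounds the degree of $\varphi$. Every other $E_i$ lies over a single value of $t$.

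Let $h$ be a germ of a function at $(0,\gamma(0))$ that vanishes on $G$. This is no condition if $G$ is absent or misses this point. On the normalized blow-up of the local ring, $t^\rho h$ vanishes along each exceptional component to at least its multiplicity. So $t^\rho h$ is integral over $J$. Extend $\gamma$ to a formal arc in $X_F$. On the graph of this arc $J$ vanishes to order at least $\nu+1$, and therefore $h$ vanishes to order at least $\nu+1-\rho>0$. In particular $h=1$ is not allowed, so $G$ is present and passes through $(0,\gamma(0))$. Applying the bound to the equations of $G$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The Hilbert schemes of the $\fP/\pi^N$ with a fixed Hilbert polynomial form a formal scheme with projective special fiber. The graphs of maps $\bP^1\to X$ of a given degree form a Zariski open subset of the generic fiber of such a formal scheme, and tangency to $V$ is a constructible condition. Let $\Sigma_j\subset X$ be the set of points $\varphi(0)$, where $\varphi$ is a rational curve of degree $\leq j$ tangent to $V$. By the proper mapping theorem, $\Sigma_j$ is constructible and compatible with extension of scalars.

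Choose a coherent model of $\cN$ and an integer $c\geq0$ such that this model is $L^c$-generated. Then every quotient line bundle of $\varphi^*\cN$ has degree at least $-c\deg\varphi$. Indeed, on a suitable model of $\bP^1$ it extends to a line bundle that is a quotient of the pulled back model. Fix $\nu$ so large that $\nu-\rho\geq\sigma$ and $\nu-\rho>c\rho$.

We claim that $g^{-1}(\Sigma_\rho)$ is Zariski dense in $Y$, which proves the theorem. Suppose not, and let $U\subset Y_0$ be the dense open complement of the reduction of its closure. For every $N$, Lemma \ref{equations} gives $K_N$, $y_N$, $\gamma_N$ and $J_N$. For $\cU$-almost all $N$ the following data are the same: an affine open of $U$ containing the reduction of $y_N$, an affine open of $\fX$ containing $\gamma_N$, the index $i$, and a generator of that affine open together with an order $j\leq2/\eta\leq\sigma$ at which its Taylor coefficient along $\gamma_N$ is a unit. So in the limit we get a point $y\in\fY(\cO_\infty)$ that reduces into $U$, and an integral jet $\gamma$ at $g(y)$ that is non-constant modulo $t^{\sigma+1}$.

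Lemma \ref{limit} gives a $\theta$-generated ideal $J$ on $\fP_{\cO_\infty}$. It vanishes on the graph of $\gamma$ modulo every power of $\pi$, hence exactly. For $\cU$-almost all $N$ the scheme $V(J_N,\pi,t-t_i)$ is a closed subscheme of $\Spec\cO_N/\pi$, so the ideal of its diagonal vanishes. This condition passes to the limit. Therefore the special fiber of $V(J)\cap\{t=t_i\}$ has length at most one, and by Nakayama's lemma so does its generic fiber.

Lemma \ref{bezout} now gives a map $\varphi$ of degree $\leq\rho$ that agrees with $\gamma$ modulo $t^{\nu+1-\rho}$. It is non-constant because $\nu-\rho\geq\sigma$. The map $\varphi^*\cN\to\Omega^1_{\bP^1}$ vanishes to order at least $\nu-\rho$ at $0$. If it were non-zero, its image would have degree less than $-c\rho$, which is impossible. So $\varphi$ is tangent to $V$ and $g(y)\in\Sigma_\rho$. This contradicts the fact that $y$ reduces into $U$.
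\end{proof}

\begin{cor}\label{maincor}
For a smooth variety $X$ of dimension $n\geq1$ with projective reduction, the following are equivalent:

(a) $X$ is uniruled;\quad (b) $K_X$ is negative on some mobile class;\quad (c) $K_X$ is not pseudo-effective.

\noindent If they fail, then $(\det Q\cdot A_1\cdots A_{n-1})\geq0$ for every torsion-free quotient $Q$ of $\Omega^1_X$ and all nef classes $A_i$ on a projective model of $X$.
\end{cor}

\begin{proof}
Conditions (b) and (c) are equivalent by Proposition \ref{morse}(ii). Theorem \ref{main} with $V=T_X$ shows that (b) implies (a).

Assume (a). By Baire's theorem, one of the sets $\Sigma_j$ for $V=T_X$ is Zariski dense. After a finite extension we get a geometrically integral closed subspace $T$ of a Hilbert space, whose general point is the graph of a rational curve $\varphi$, such that $\varphi\mapsto\varphi(0)$ is dominant. By generic smoothness, for general $\varphi$ the bundle $\varphi^*T_X$ is generated at $0$ by global sections. It also receives a non-zero map from $T_{\bP^1}$, so $\deg\varphi^*K_X\leq-2$. Let $\fZ$ be the universal family over the flat closure of $T$, and let $A$ be the pullback to $\fZ$ of an ample class on $T_0$. Then
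$$(K_X\cdot A^{\dim T}\cdot Z)=\deg(\varphi^*K_X)\,(A^{\dim T}\cdot T)<0,$$
which gives (b).

For the last assertion, suppose that the intersection number is negative. The subsheaf $V=Q^\vee\subset T_X$ is saturated and is a subbundle outside codimension two. Theorem \ref{main} with $g=\mathrm{id}$ shows that $X$ is uniruled.
\end{proof}

\section{Two consequences and a question}

For a smooth model the criterion can be tested on the special fiber.

\begin{cor}\label{good}
Let $\fX$ be a smooth projective model of a variety $X$. If $K_{X_0}$ is not pseudo-effective, then $X$ is uniruled.
\end{cor}

\begin{proof}
Suppose that $X$ is not uniruled, and let $L$ be an ample class. By Corollary \ref{maincor} there is a modification with $\mu^*(K_{X_0}+L)=A+E$, where $A$ is nef and $E$ is effective. Let $\overline E$ be the special fiber of the flat closure of the generic fiber of $E$. The divisor class $\mu_*(A\cap[X_0'])+\mu_*[\overline E]$ on $X_0$ is pseudo-effective. It has the same intersection numbers as $K_{X_0}+L$ with all products of $n-1$ line bundles. By the Hodge index theorem the two classes are numerically equivalent. Now let $L$ tend to zero.
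\end{proof}

The complex counterpart of the next statement is usually deduced from Yau's theorem.

\begin{cor}
Let $X$ be a smooth variety with projective reduction whose canonical bundle is torsion. Then $T_X$ is slope semistable with respect to every ample class on every projective model.
\end{cor}

\begin{proof}
The class $K_X$ vanishes on all mobile classes, so the last assertion of Corollary \ref{maincor} applies.
\end{proof}

Our method does not address the case of the question of Hansen and Li left open by \cite{Pet} and \cite{Ach}, namely Hodge symmetry in degree two for singular reduction. It does suggest looking for a structure theory that accounts for the asymmetry. In Petrov's examples the asymmetry comes from an abeloid factor of a finite \'etale cover, and it disappears on that cover.

\begin{que}
Let $X$ be a smooth variety with projective reduction and torsion canonical bundle. Does $X$ have a finite \'etale cover that satisfies Hodge symmetry?
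\end{que}

\end{document}
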